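\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\tr}{\mathop{\mathrm{Tr}}}
\newcommand{\av}{\mathop{\mathrm{av}}}
\newcommand{\loc}{\mathrm{loc}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\title{Large data scattering for the repulsive Hartree equation\\ with infinitely many particles in the optimal Schatten classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Hartree equation for density matrices on $\R^d$, $d\ge3$, with a repulsive short range interaction such as the Yukawa potential. We prove that every nonnegative datum in the Schatten class $\Sch^\alpha$, $\alpha<\frac{d+1}{d}$, scatters, and that the wave operators are bijective. No smallness, regularity or localization is assumed, and the mass and the energy may both be infinite. The range of $\alpha$ is optimal. The main new tool is a long time trace estimate for Schr\"odinger propagators with large time-dependent potentials. It shows that weakly occupied orbitals have almost no effect on the others in time average, which makes an interaction Morawetz estimate available.
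\end{abstract}

\section{Introduction}

The mean field dynamics of a system of fermions is described by the Hartree equation
\begin{equation}\label{H}
i\partial_t\gamma=[-\Delta+w*\rho_\gamma,\gamma],\qquad \gamma(0)=\gamma_0 .
\end{equation}
Here $\gamma(t)$ is a nonnegative operator on $L^2(\R^d)$, $w$ is the interaction, and $\rho_\gamma=\sum_j\lambda_j|f_j|^2$ is the density of $\gamma=\sum_j\lambda_j|f_j\rangle\langle f_j|$. The number of particles is $\tr\gamma$. When it is infinite, the density is controlled by the orthonormal Strichartz estimates of Frank, Lewin, Lieb and Seiringer \cite{FLLS} and of Frank and Sabin \cite{FS}:
\begin{equation}\label{OS}
\Big\|\sum_j c_j|e^{it\Delta}f_j|^2\Big\|_{L^p(\R;L^q)}\lesssim\|c\|_{\ell^{2q/(q+1)}}
\end{equation}
for every orthonormal system $\{f_j\}$, provided that
\begin{equation}\label{adm}
\frac2p+\frac dq=d,\qquad 1\le q<\frac{d+1}{d-1}.
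\end{equation}
From \eqref{OS}, Frank and Sabin \cite{FS} deduced global well-posedness for data of any size. Namely, if \eqref{adm} holds, $w\in L^{q'}$ and $\gamma_0\in\Sch^{2q/(q+1)}$, then \eqref{H} has a unique solution $\gamma\in C(\R;\Sch^{2q/(q+1)})$ with $\rho_\gamma\in L^p_\loc(\R;L^q)$. It has the form $\gamma(t)=U(t)\gamma_0U(t)^*$, where $U$ is the propagator of $-\Delta+w*\rho_\gamma$. These results cover all the classes $\Sch^\alpha$ with $\alpha<\frac{d+1}d$.

The long time behavior of these solutions has been understood only in perturbative regimes. Scattering for small data or weak interactions is proved, for example, in \cite{PS} and \cite{HH}, and for small perturbations of homogeneous states in \cite{LS}, \cite{CHP}, \cite{CdS} and \cite{Ha}. Large data scattering for repulsive interactions is known in the energy space, see \cite{GV} and \cite{N} for a single orbital. Those proofs rest on Morawetz estimates and on the conservation of mass and energy. For $\gamma_0\in\Sch^\alpha$ with $\alpha>1$, mass, momentum and energy are in general all infinite or undefined. To our knowledge, it was not known for any $\alpha>1$ whether all large solutions scatter.

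The purpose of this paper is to settle this problem in the whole range of $\alpha$, for $d\ge3$ and repulsive short range interactions. We assume the following.
\begin{itemize}
\item[(W)] $w\in C^2(\R^d\setminus\{0\};\R)$ is radial and nonincreasing in $|x|$, and for some $\delta\in(0,1]$,
\[
|\nabla^jw(x)|\lesssim|x|^{-1-j}\langle x\rangle^{1+j-d-\delta},\qquad j=0,1,2 .
\]
\end{itemize}
Any positive multiple of the Yukawa potential $e^{-|x|}/|x|$, of a Gaussian, or of $\langle x\rangle^{-d-\delta}$ satisfies (W). Such a $w$ is nonnegative and belongs to $L^b$ for $1\le b<d$. Hence the theorem of Frank and Sabin applies with $q$ close to $\frac{d+1}{d-1}$.

\begin{thm}\label{main}
Let $d\ge3$ and assume \emph{(W)}. Let $1\le\alpha<\frac{d+1}{d}$ and $0\le\gamma_0\in\Sch^\alpha$, and let $\gamma(t)=U(t)\gamma_0U(t)^*$ be the solution of \eqref{H}.
\begin{enumerate}
\item[(i)] For every $(p,q)$ satisfying \eqref{adm}, the estimate \eqref{OS} holds with $U(t)$ in place of $e^{it\Delta}$, with a constant depending on $d,q,w$ and $\gamma_0$. In particular, $\rho_\gamma\in L^p(\R;L^q)$ if $\alpha\le\frac{2q}{q+1}$.
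\item[(ii)] There exist $0\le\gamma_\pm\in\Sch^\alpha$ such that
\[
\lim_{t\to\pm\infty}\|\gamma(t)-e^{it\Delta}\gamma_\pm e^{-it\Delta}\|_{\Sch^\alpha}=0 .
\]
\end{enumerate}
\end{thm}

\begin{corollary}\label{complete}
Under the assumptions of Theorem \ref{main}, the maps $\gamma_0\mapsto\gamma_\pm$ are bijections of $\{\gamma\in\Sch^\alpha\mid\gamma\ge0\}$ onto itself.
\end{corollary}

\begin{remark}
The range of $\alpha$ cannot be enlarged. By \cite{FLLS}, there is a bounded, compactly supported $Z(t,x)\ge0$ such that $B=\int e^{-it\Delta}Z(t)e^{it\Delta}dt\notin\Sch^{d+1}$. By duality, $\tr(B\gamma)=\infty$ for some $0\le\gamma\in\Sch^{(d+1)/d}$. So at $\alpha=\frac{d+1}d$ even the density of the free evolution need not be locally integrable. We do not treat $d\le2$ or long range interactions.
\end{remark}

The proof of Theorem \ref{main} depends on the following linear estimate. It requires no smallness, no regularity in time and no spectral assumption.

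\begin{thm}\label{trace}
Let $d\ge3$, $\frac2{\tilde p}+\frac d{\tilde q}=2$ and $\frac{d+1}2<\tilde q<\infty$. Let $V$ and $Z$ be real functions on $\R\times\R^d$ such that $|V|\le Z$ and
\[
\sup_{|J|=1}\Big(\|V\|_{L^1(J;L^\infty)}+\|Z\|_{L^1(J;L^{(d+1)/2})}+\|Z\|_{L^{\tilde p}(J;L^{\tilde q})}\Big)<\infty,
\]
where $J$ runs over intervals. Let $U(t)$ be the propagator of $-\Delta+V(t)$ and $B_I=\int_IU(t)^*Z(t)U(t)\,dt$. Then for every integer $n\ge0$ and every interval $I$ of length $2^n$,
\[
\tr(B_I-4)_+\lesssim 2^n(n+1)^{d+2}.
\]
\end{thm}

The operator $B_I$ need not be trace class. Theorem \ref{trace} says that, up to a term bounded independently of $I$, it has a trace which grows almost linearly in $|I|$.

We use this as follows. Split $\gamma_0$ into a heavy part, with eigenvalues larger than $\mu$, and a light part. The heavy part has finite mass $M\lesssim\mu^{1-\alpha}$. It satisfies an interaction Morawetz inequality, of the type introduced in \cite{CKSTT1}, in which the light part acts as an external force. The resulting error is $M$ times the rate of interaction between the two parts. The Strichartz estimates on unit intervals bound this rate only by a Schatten norm of the light part, which is not enough when $\alpha$ is close to $\frac{d+1}d$. Theorem \ref{trace} bounds its time average by $\mu|\log\mu|^{d+2}$. The error is therefore $O(\mu^{2-\alpha}|\log\mu|^{d+2})$, which tends to zero with $\mu$.

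Since the energy is infinite, the Morawetz functional must be truncated in frequency, as in \cite{CKSTT2}. We truncate the relative momentum of two particles, and average over the truncation scale, as was done for spatial scales in \cite{DM}. The passage from decay in time average to scattering follows the method of Lin and Strauss \cite{LiS}, in the form given in \cite{T} and \cite{DM}.

Section \ref{s2} collects Strichartz estimates for the Hartree propagator. Theorem \ref{trace} is proved in Section \ref{s3} and the Morawetz estimate in Section \ref{s4}. Section \ref{s5} contains the proofs of Theorem \ref{main} and Corollary \ref{complete}.

\subsubsection*{Notations}
\begin{itemize}
\item $\Sch^b$ is the Schatten class, and $\|\cdot\|$ without subscript is the operator norm or a Hilbert space norm. We write $U_0(t)=e^{it\Delta}$, $D=-i\nabla$ and $U(t,t_0)=U(t)U(t_0)^*$. The letter $J$ always denotes an interval of length one.
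\item For $d<\kappa<\infty$ and an interval $I$ we set
\[
X_\kappa(I)=L^{\frac{\kappa}{\kappa-d}}(I;L^{\frac\kappa2}),\qquad Y_\kappa(I)=L^{\frac\kappa d}(I;L^{\frac{\kappa}{\kappa-2}}),
\]
which are dual to each other. We define $\kappa^\dagger$ by $\frac1\kappa+\frac1{\kappa^\dagger}=\frac1d$. The pairs \eqref{adm} with $q>1$ are the exponents of $Y_\kappa$ with $\kappa>d+1$, and then $\frac{2q}{q+1}=\kappa'$.
\item For a family of operators $S(t)$ and a real function $W$ on $I\times\R^d$, $WS$ is the operator $f\mapsto W(t)S(t)f$ from $L^2(\R^d)$ to $L^2(I\times\R^d)$. The density of $S(t)\sigma S(t)^*$ is denoted by $\rho[S,\sigma]$.
\item $GF(t)=\int_{t'\in I,\,t'<t}U_0(t-t')F(t')\,dt'$ is the retarded Duhamel operator on $I$.
\item For $f\ge0$ we write $\av f=\limsup_{T\to\infty}\frac1T\int_0^Tf(t)\,dt$.
\end{itemize}

\section{Strichartz estimates for the Hartree propagator}\label{s2}

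\subsection{Linear estimates}
The dual form of \eqref{OS}, proved in \cite{FS}, is
\begin{equation}\label{dual}
\|WU_0\|_{\Sch^{2\kappa}}^2\lesssim\|W^2\|_{X_\kappa(I)},\qquad d+1<\kappa<\infty .
\end{equation}
Bounds of this form give bounds on densities, because for $\sigma\ge0$
\begin{equation}\label{holder}
\iint W^2\rho[S,\sigma]\,dx\,dt=\|WS\sigma^{1/2}\|_{\Sch^2}^2\le\|WS\|_{\Sch^{2\kappa}}^2\|\sigma\|_{\Sch^{\kappa'}} .
\end{equation}
We also use the theorem of Gohberg and Krein \cite{GK} on triangular truncation: for $1<b<\infty$, multiplication of the kernel of an operator on $L^2(I;L^2(\R^d))$ by $1_{t>t'}$ is a bounded map on $\Sch^b$. In particular,
\begin{equation}\label{GK}
\|W_1GW_2\|_{\Sch^b}\lesssim\|(W_1U_0)(W_2U_0)^*\|_{\Sch^b}.
\end{equation}

\begin{lemma}\label{pert}
Let $V\in L^1_\loc(\R;L^\infty)$ be real, let $U$ be the propagator of $-\Delta+V(t)$, and let $I=[t_0,t_1]$. Write $S=U(\cdot,t_0)$ and $S_0=U_0(\cdot-t_0)$, and let $\kappa,s\in(d+1,\infty)$.
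\begin{enumerate}
\item[(i)] $\|WS\|_{\Sch^{2\kappa}}\lesssim(1+\|V\|_{L^1(I;L^\infty)})\|W^2\|_{X_\kappa(I)}^{1/2}$.
\item[(ii)] There is $\epsilon_s>0$ such that, if $\|V\|_{X_s(I)}\le\epsilon_s$, then
\[
\||V|^{1/2}S\|\lesssim\|V\|_{X_s(I)}^{1/2},\qquad \|W(S-S_0)\|_{\Sch^{2\kappa}}\lesssim\|V\|_{X_s(I)}\|W^2\|_{X_\kappa(I)}^{1/2}.
\]
\end{enumerate}
The constants do not depend on $I$.
\end{lemma}

\begin{proof}
We have $S=S_0-iGVS$. Minkowski's inequality in the Duhamel integral and \eqref{dual} give (i). By \eqref{dual} and \eqref{GK},
\[
\||V|^{1/2}G|V|^{1/2}\|\lesssim\|V\|_{X_s},\qquad \|WG|V|^{1/2}\|_{\Sch^{2\kappa}}\lesssim\|W^2\|_{X_\kappa}^{1/2}\|V\|_{X_s}^{1/2}.
\]
If $\epsilon_s$ is small, the first norm is at most $\frac12$. Since $|V|^{1/2}S$ is bounded, we get $\||V|^{1/2}S\|\le2\||V|^{1/2}S_0\|$, and (ii) follows.
\end{proof}

\subsection{Uniform bounds on unit intervals}\label{s22}
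Let $\gamma$ be as in Theorem \ref{main}. We fix
\[
r\in(d+1,2d)\ \text{ with }\ r\le\alpha',\qquad s=r^\dagger\in(2d,\infty),\qquad \beta=r',\qquad q=\tfrac r{r-2}.
\]
Then $\gamma_0\in\Sch^\beta$, $\beta<2$, $1<q<2$ and $w\in L^1\cap L^{r/2}$. We put
\[
\omega(x)=C_w|x|^{-2}\langle x\rangle^{2-d-\delta},\qquad \rho=\rho_\gamma,\qquad V=w*\rho,\qquad Z=\omega*\rho,
\]
where $C_w$ is so large that $w\le\omega$. Thus $0\le V\le Z$. The Hardy--Littlewood--Sobolev inequality gives
\begin{equation}\label{HLS}
\|\omega*\varrho\|_{X_{\kappa^\dagger}(I)}\lesssim\|\varrho\|_{Y_\kappa(I)},\qquad d<\kappa<\infty .
\end{equation}
From now on, whenever $\gamma$ is involved, implicit constants may depend on $\gamma_0$.

\begin{lemma}\label{local}
Uniformly in $J$, we have
\[
\|\rho\|_{Y_r(J)}+\|V\|_{L^1(J;L^2\cap L^\infty)}+\|Z\|_{X_s(J)}+\|Z\|_{L^1(J;L^{(d+1)/2})}\lesssim1,
\]
and, for $d+1<\kappa<\infty$ and $\sigma\ge0$,
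\begin{equation}\label{locS}
\|WU\|_{\Sch^{2\kappa}}^2\lesssim\|W^2\|_{X_\kappa(J)},\qquad\|\rho[U,\sigma]\|_{Y_\kappa(J)}\lesssim\|\sigma\|_{\Sch^{\kappa'}} .
\end{equation}
\end{lemma}

\begin{proof}
Let $I$ have length $\tau$ and put $y=\|\rho\|_{Y_r(I)}<\infty$. Since $\|V\|_\infty\le\|w\|_{r/2}\|\rho\|_q$, Lemma \ref{pert} (i) and \eqref{holder} give
\[
y\lesssim(1+\tau^{1-d/r}y)^2\|\gamma_0\|_{\Sch^\beta}.
\]
By continuity in $\tau$, we have $y\lesssim1$ for $\tau\le\tau_0$, with $\tau_0>0$ independent of the position of $I$. This proves the bound on $\rho$. Since $w,\omega\in L^1$, both $V$ and $Z$ are bounded in $L^1(J;L^q)$. The other bounds on $V$ and $Z$ follow from \eqref{HLS} and interpolation, as $q<2\le\frac{d+1}2<\frac s2$. Lemma \ref{pert} (i) then gives \eqref{locS}.
\end{proof}

\section{A long time trace estimate}\label{s3}

\subsection{Proof of Theorem \ref{trace}}
In this subsection $V$ and $Z$ are as in Theorem \ref{trace}, and $s=2\tilde q$. We write $N(\lambda;A)$ for the number of singular values of $A$ larger than $\lambda$. We first count the large singular values of a Birman--Schwinger operator. The proof interpolates between a Hilbert--Schmidt bound, which comes from the dispersive estimate, and an operator bound. This technique is due to \cite{FS}, and is developed for general unitary groups in \cite{Ho}. We apply it to the pieces of a Whitney decomposition in time, as in \cite{KT}.

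\begin{lemma}\label{count}
Let $|I|=2^n$ and $\mathcal T=Z^{1/2}GZ^{1/2}$ on $L^2(I\times\R^d)$. Then $N(\frac12;\mathcal T)\lesssim2^n(n+1)^{d+1}$.
\end{lemma}

\begin{proof}
Divide $I$ dyadically down to unit intervals. Let $\mathcal T_*$ be the part of $\mathcal T$ in which $t$ and $t'$ lie in the same unit interval or in adjacent ones. It is the sum of two operators, each of which is a direct sum of at most $2^n$ blocks. By \eqref{dual} and \eqref{GK}, each block is $O(1)$ in $\Sch^s$. Hence $\|\mathcal T_*\|_{\Sch^s}^s\lesssim2^n$.

The remainder is $\sum_{0\le k<n}\mathcal T_k$. Here $\mathcal T_k$ is the sum of the blocks $1_{I_1}\mathcal T1_{I_2}$ over the dyadic intervals $I_1,I_2$ of length $2^k$ which are not adjacent but have adjacent parents. For such a pair, and for $W_j$ supported in $I_j\times\R^d$, unitarity and the kernel bound $|U_0(t)(x,x')|\lesssim|t|^{-d/2}$ give
\[
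\|W_1GW_2\|\le\prod_{j=1}^2\|W_j\|_{L^2_tL^\infty_x},\qquad \|W_1GW_2\|_{\Sch^2}\lesssim2^{-kd/2}\prod_{j=1}^2\|W_j\|_{L^2_tL^2_x}.
\]
Bilinear complex interpolation yields
\[
\|W_1GW_2\|_{\Sch^{d+1}}\lesssim2^{-\frac{kd}{d+1}}\prod_{j=1}^2\|W_j\|_{L^2_tL^{d+1}_x}.
\]
We take $W_j=1_{I_j}Z^{1/2}$, for which $\|W_j\|^2_{L^2_tL^{d+1}_x}\lesssim2^k$. Then $\|1_{I_1}\mathcal T1_{I_2}\|_{\Sch^{d+1}}^{d+1}\lesssim2^k$. Each $\mathcal T_k$ is a sum of a bounded number of direct sums of at most $2^{n-k}$ blocks, so $\|\mathcal T_k\|_{\Sch^{d+1}}^{d+1}\lesssim2^n$. Therefore
\[
N(\tfrac12;\mathcal T)\le N(\tfrac14;\mathcal T_*)+N\Big(\tfrac14;\sum_k\mathcal T_k\Big)\lesssim2^n+2^nn^{d+1}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{trace}]
(Step 1) We show that
\begin{equation}\label{NB}
N(4;B_I)\lesssim2^n(n+1)^{d+1}.
\end{equation}
Let $t_0$ be the left endpoint of $I$, and put $\mathcal A=Z^{1/2}U(\cdot,t_0)$ and $\mathcal A_0=Z^{1/2}U_0(\cdot-t_0)$. By Lemma \ref{pert} (i), $\mathcal A$ is compact, and $B_I$ is unitarily equivalent to $\mathcal A^*\mathcal A$. Write $V=\theta Z$ with $|\theta|\le1$. Then
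\[
\mathcal A=\mathcal A_0-i\mathcal T\theta\mathcal A,\qquad \mathcal A_0\mathcal A_0^*=\mathcal T+\mathcal T^*.
\]
Let $N=N(\frac12;\mathcal T)$, and split $\mathcal T=\mathcal T'+\mathcal T''$ with $\operatorname{rank}\mathcal T'\le N$ and $\|\mathcal T''\|\le\frac12$. The second identity shows that $N(1;\mathcal A_0)\le2N$. Hence there is a subspace of codimension at most $3N$ on which
\[
\|\mathcal A_0f\|\le\|f\|\qquad\text{and}\qquad\mathcal T'\theta\mathcal Af=0 .
\]
On this subspace the first identity gives $\|\mathcal Af\|\le\|f\|+\frac12\|\mathcal Af\|$, that is, $\|\mathcal Af\|^2\le4\|f\|^2$. The min-max principle and Lemma \ref{count} imply \eqref{NB}.

(Step 2) Let $\Sigma_n=\sup_{|I|=2^n}\tr(B_I-4)_+$. Since $\|B_J\|\lesssim1$, \eqref{NB} gives $\Sigma_0\lesssim1$. For a self-adjoint operator $A$, $\tr A_+$ is the supremum of $\tr(PA)$ over orthogonal projections $P$ of finite rank, so it is subadditive in $A$. If $I_1$ and $I_2$ are the two halves of $I$, then $B_I=B_{I_1}+B_{I_2}$, and
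\begin{align*}
\tr(B_I-4)_+&\le\tr(B_I-8)_++4N(4;B_I)\\
&\le\tr(B_{I_1}-4)_++\tr(B_{I_2}-4)_++4N(4;B_I).
\end{align*}
Thus $2^{-n}\Sigma_n\le2^{-(n-1)}\Sigma_{n-1}+C(n+1)^{d+1}$. Summing in $n$ proves the theorem.
\end{proof}

\subsection{Interaction between heavy and light orbitals}
We return to the setting of Subsection \ref{s22}. For $0<\mu<\frac12$ we split $\gamma_0=\gamma_h+\gamma_\ell$, where $\gamma_h=\gamma_01_{(\mu,\infty)}(\gamma_0)$, and we put
\[
\rho_h=\rho[U,\gamma_h],\qquad\rho_\ell=\rho[U,\gamma_\ell],\qquad M=\tr\gamma_h,\qquad E_\mu(t)=\int\rho_h\,(\omega*\rho_\ell)\,dx .
\]
The operator $\gamma_h$ has finite rank. Moreover $\|\gamma_\ell\|\le\mu$ and $M\le\mu^{1-\beta}\|\gamma_0\|_{\Sch^\beta}^\beta$. Implicit constants will not depend on $\mu$.

\begin{proposition}\label{light}
We have $\av E_\mu\lesssim\mu|\log\mu|^{d+2}$. In particular, $M\av E_\mu\to0$ as $\mu\to0$.
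\end{proposition}

\begin{proof}
Let $|I|=T=2^n$ and $B=\int_IU(t)^*(\omega*\rho_h)U(t)\,dt$. Since $\omega$ is even, $\int_IE_\mu\,dt=\tr(B\gamma_\ell)$. By Lemma \ref{local}, Theorem \ref{trace} applies to $V$ and $Z$. We have $0\le B\le B_I$, and therefore
\[
\tr(B-4)_+\lesssim T(n+1)^{d+2}.
\]
Fix $r_0\in(d+1,r)$. Then $r_0^\dagger>d+1$, so \eqref{HLS} and \eqref{locS} give
\[
\|\omega*\rho_h\|_{X_{r_0}(J)}\lesssim\|\rho_h\|_{Y_{r_0^\dagger}(J)}\lesssim M .
\]
We apply \eqref{locS} on each unit interval and obtain $\|B\|_{\Sch^{r_0}}\lesssim TM$. Hence $\|\min(B,4)\|_{\Sch^r}\lesssim(TM)^\vartheta$, where $\vartheta=r_0/r<1$. Writing $B=(B-4)_++\min(B,4)$, we find
\[
\frac1T\int_IE_\mu\,dt\lesssim\mu(n+1)^{d+2}+M^\vartheta T^{\vartheta-1}\|\gamma_0\|_{\Sch^\beta}.
\]
Choose the least $n$ with $T^{1-\vartheta}\ge\mu^{-2}$. Then $n\lesssim|\log\mu|$, and the second term is $O(\mu)$ because $M^\vartheta\lesssim\mu^{-1}$. The position of $I$ is arbitrary, so the first claim follows. The second one follows from $\beta<2$.
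\end{proof}

\section{Interaction Morawetz estimate with infinite energy}\label{s4}

In this section $\mu$ is fixed. We set
\[
Q_\mu(t)=\iint\langle x_1-x_2\rangle^{-7}\rho_h(t,x_1)\rho_h(t,x_2)\,dx_1dx_2
\]
and prove the following estimate.

\begin{proposition}\label{mor}
We have $\av Q_\mu\lesssim M\av E_\mu$.
\end{proposition}

Write $\gamma_h=\sum_j\lambda_j|f_j\rangle\langle f_j|$, and let $u=(\lambda_j^{1/2}U(t)f_j)_j$. This is a vector-valued function with $|u|^2=\rho_h$. Put
\[
\Psi=u(x_1)\otimes u(x_2),\qquad\Phi=u(x_1)\otimes u(x_2)\otimes u(x_3),
\]
so that $\|\Psi\|^2=M^2$ and $\|\Phi\|^2=M^3$. They solve the Schr\"odinger equations with Hamiltonian $H_0+\mathbf V$, where $H_0=\sum_iD_i^2$ and $\mathbf V=\sum_iV(t,x_i)$, and $i$ runs over two or three particles. Both are invariant under simultaneous permutations of the variables and of the tensor factors.

Let $x_{ij}=x_i-x_j$, and let $P_{ij}=\frac12(D_i-D_j)$ be the momentum conjugate to $x_{ij}$. The operator $H_0-2P_{ij}^2$ commutes with $x_{ij}$ and $P_{ij}$. Fix a radial $m\in C_0^\infty(\R^d;[0,1])$ with $m(\xi)=1$ for $|\xi|\le1$ and $m(\xi)=0$ for $|\xi|\ge2$. For $K\in\{1,2,4,\dots\}$ we set
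\[
m_{ij}=m(P_{ij}/K),\qquad\tilde m_{12}=(\nabla m)(P_{12}/K).
\]

\subsection{Auxiliary estimates}
Let $\varphi\in C_0^\infty(\{|x|<1\})$ be nonnegative, radial and nonincreasing, with integral one. We define
\[
w_K=K^d\varphi(K\cdot)*w,\qquad k_K(z)=K^d\langle Kz\rangle^{-2d-2},\qquad g_K(x)=\frac{K\langle x\rangle^{3-d-\delta}}{|x|\langle Kx\rangle^{2}} .
\]

\begin{lemma}\label{weights}
The function $w_K$ is radial and nonincreasing, and uniformly in $K$,
\begin{gather}
K|w-w_K|\lesssim g_K,\qquad|\nabla w_K|\lesssim\min(\omega,K^2\langle Kx\rangle^{-2}),\label{w1}\\
|\nabla^2w_K(x+z)|\lesssim K\langle Kz\rangle^{d+\delta}g_K(x),\label{w2}\\
\sum_Kg_K\lesssim\omega,\qquad k_K*g_K\lesssim g_K,\qquad k_K*\omega\lesssim\omega.\label{w3}
\end{gather}
\end{lemma}

\begin{proof}
A convolution of nonnegative radial nonincreasing functions is again such a function. For $|x|\le2/K$, the bound $w\lesssim|x|^{-1}$ gives $|\nabla^jw_K|\lesssim K^{1+j}$. For $|x|\ge2/K$, $w_K$ satisfies the bounds in (W), and Taylor's formula gives $|w-w_K|\lesssim K^{-2}|x|^{-3}\langle x\rangle^{3-d-\delta}$. This proves \eqref{w1} and
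\[
|\nabla^2w_K|\lesssim K^3\langle Kx\rangle^{-3}\langle x\rangle^{3-d-\delta}.
\]
Peetre's inequality then gives \eqref{w2}. The first bound in \eqref{w3} is a summation of geometric series. Finally, for $j\ge0$, the means of $g_K$ and $\omega$ over the ball of center $x$ and radius $2^j/K$ are $O(2^{j(d+\delta)}g_K(x))$ and $O(2^{j(d+\delta)}\omega(x))$. Since $\delta\le1$, the last two bounds follow.
\end{proof}

\begin{lemma}\label{smooth}
Uniformly in $J$, with all norms taken in $L^2$ over $t\in J$ and the space variables,
\begin{gather}
\sum_K\|\langle x_{12}\rangle^{-1}(1-m_{12})\Psi\|^2+\sum_K\|Z(x_1)^{1/2}\tilde m_{12}\Psi\|^2\lesssim M^2,\label{a}\\
\sup_K\||x_{13}|^{-1}m_{12}\Phi\|^2+\sup_K\||x_{13}|^{-1}m_{12}m_{32}\Phi\|^2\lesssim M^3,\label{b}\\
\sum_K\|K\langle Kx_{13}\rangle^{-1}m_{12}(1-m_{32})\Phi\|^2\lesssim M^3 .\label{c}
\end{gather}
\end{lemma}

\begin{proof}
We have $\|\mathbf V\|_{L^1(J;L^\infty)}\lesssim1$. By Duhamel's formula and Minkowski's inequality, it suffices to prove the estimates for a free solution $e^{-itH_0}F$, with $\|F\|^2$ on the right hand side. All the Fourier multipliers then act on $F$. We use the Kato--Yajima estimate \cite{KY} and the local smoothing estimate \cite{BK}, the latter after rescaling:
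\[
\||x|^{-1}e^{it\Delta}f\|_{L^2_{t,x}}\lesssim\|f\|,\qquad\|K\langle Kx\rangle^{-1}e^{it\Delta}f\|_{L^2_{t,x}}\lesssim K^{1/2}\||D|^{-1/2}f\|.
\]
They hold for $d\ge3$, also for functions with values in a Hilbert space, and we apply them in the variable $x_{12}$ or $x_{13}$.

The first estimate gives \eqref{b}. The second one, with $K=1$, bounds the first sum in \eqref{a}. For the second sum in \eqref{a}, we use \eqref{dual} in the variable $x_1$, together with $\|Z\|_{X_s(J)}\lesssim1$ and $\sum_K\|\tilde m_{12}F\|^2\lesssim\|F\|^2$.

For \eqref{c} we insert $1=m_{13}+(1-m_{13})$. Since $P_{32}=P_{12}-P_{13}$, the symbol of $m_{12}(1-m_{32})m_{13}$ is supported in $K\le|P_{32}|\le4K$. These regions have bounded overlap, and $K\langle Kx\rangle^{-1}\le|x|^{-1}$, so the Kato--Yajima estimate applies. For the other part we use local smoothing and the bound $\sum_KK|\xi|^{-1}(1-m(\xi/K))^2\le2$.
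\end{proof}

\subsection{Proof of Proposition \ref{mor}}
We call a family of functions $e_K(t)$ \emph{negligible} if
\[
\sup_J\sum_K\Big(\int_J|e_K|\,dt\Big)^2<\infty .
\]
This supremum may depend on $\mu$. By Lemma \ref{local},
\begin{equation}\label{Zrho}
\int_J\int Z\rho_h\,dx\,dt\le\|Z\|_{X_s(J)}\|\rho_h\|_{Y_s(J)}\lesssim M .
\end{equation}
Together with \eqref{w3}, this shows that the family $\int\rho_h\,(g_K*\rho)\,dx$ is negligible.

(Step 1) Let $a(x)=\langle x\rangle$, and define
\[
A_0=\nabla a(x_{12})\cdot P_{12}+P_{12}\cdot\nabla a(x_{12}),\qquad A_K=m_{12}A_0m_{12}.
\]
Then $\|A_K\|\lesssim K$, and $[H_0,A_K]$ is bounded. Hence $\langle\Psi,A_K\Psi\rangle$ is absolutely continuous, with derivative $\langle\Psi,i[H_0+\mathbf V,A_K]\Psi\rangle$. Since $d\ge3$,
\[
\nabla^2a\ge0,\qquad-\Delta^2a=\frac{(d-1)(d-3)}{a^3}+\frac{6(d-3)}{a^5}+\frac{15}{a^7}\ge\frac{15}{a^7}.
\]
Therefore $i[H_0,A_0]=8P_{12}\cdot(\nabla^2a)P_{12}-2\Delta^2a\ge30\langle x_{12}\rangle^{-7}$, and
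\begin{equation}\label{kin}
\langle\Psi,i[H_0,A_K]\Psi\rangle\ge15Q_\mu-30\|\langle x_{12}\rangle^{-1}(1-m_{12})\Psi\|^2 .
\end{equation}
The last term is negligible by \eqref{a}.

Let $V_K=w_K*\rho$ and $\mathbf V_K=V_K(x_1)+V_K(x_2)$. We split $\langle\Psi,i[\mathbf V,A_K]\Psi\rangle=I_1+I_2+I_3$, where
\begin{align*}
I_1&=\langle\Psi,i[\mathbf V-\mathbf V_K,A_K]\Psi\rangle,\\
I_2&=2\operatorname{Re}\langle\Psi,i[\mathbf V_K,m_{12}]A_0m_{12}\Psi\rangle,\\
I_3&=\langle m_{12}\Psi,i[\mathbf V_K,A_0]m_{12}\Psi\rangle .
\end{align*}
By symmetry, $x_1$ and $x_2$ give equal contributions to each term.

(Step 2) We show that $I_1$ and $I_2$ are negligible. There is a Schwartz function $\chi$ such that
\[
m_{12}F=\int K^d\chi(Kz)F(x_1-z,x_2+z)\,dz .
\]
Let $R=\int k_K(z)|\Psi(x_1-z,x_2+z)|\,dz$. Then we have the pointwise bounds
\[
|m_{12}\Psi|\lesssim R,\qquad|A_0m_{12}\Psi|+|A_K\Psi|\lesssim KR .
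\]
By the Cauchy--Schwarz inequality, for every $f\ge0$,
\begin{equation}\label{R}
\iint f(x_1)R^2\,dx_1dx_2\lesssim M\int\rho_h\,(k_K*f)\,dx .
\end{equation}
It follows from \eqref{w1}, \eqref{w3} and \eqref{R} that
\[
|I_1|\lesssim\iint(g_K*\rho)(x_1)\,(|\Psi|^2+R^2)\lesssim M\int\rho_h\,(g_K*\rho)\,dx,
\]
so $I_1$ is negligible.

Next we expand $V_K(x_1-z)-V_K(x_1)$ to first order in $z$. The linear term produces a constant multiple of $K^{-1}\nabla V_K(x_1)\cdot\tilde m_{12}\Psi$, and the remainder is controlled by \eqref{w2}. Since $|\nabla V_K|\lesssim Z$, we obtain
\[
K\,|[V_K(x_1),m_{12}]\Psi|\lesssim Z(x_1)|\tilde m_{12}\Psi|+(g_K*\rho)(x_1)R .
\]
We use \eqref{R} and \eqref{w3} again, and get
\[
|I_2|\lesssim\Big(M\int Z\rho_h\,dx\Big)^{1/2}\|Z(x_1)^{1/2}\tilde m_{12}\Psi\|+M\int\rho_h\,(g_K*\rho)\,dx .
\]
This is negligible by \eqref{Zrho}, \eqref{a} and the Cauchy--Schwarz inequality in time.

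(Step 3) A direct computation gives
\[
I_3=-2\langle m_{12}\Psi,\nabla a(x_{12})\cdot\nabla V_K(x_1)\,m_{12}\Psi\rangle .
\]
We write $V_K=w_K*\rho_h+w_K*\rho_\ell$. By \eqref{w1}, \eqref{w3} and \eqref{R}, the contribution of $\rho_\ell$ is $O(ME_\mu)$, uniformly in $K$. The contribution of $\rho_h$ is
\[
2\langle m_{12}\Phi,\Gamma\,m_{12}\Phi\rangle,\qquad\Gamma=-\nabla a(x_{12})\cdot\nabla w_K(x_{13}).
\]
Let $\Phi'=m_{12}m_{32}\Phi$. The function $|\Phi'|$ is symmetric in $x_1$ and $x_3$. Hence
\[
\langle\Phi',\Gamma\Phi'\rangle=\frac12\int\big(\nabla a(x_{12})-\nabla a(x_{32})\big)\cdot\big(-\nabla w_K(x_{13})\big)|\Phi'|^2\ge0 .
\]
Indeed, $-\nabla w_K(x_{13})$ is a nonnegative multiple of $x_{13}=x_{12}-x_{32}$, and $a$ is convex. Moreover, \eqref{w1} gives
\begin{multline*}
|\langle m_{12}\Phi,\Gamma\,m_{12}\Phi\rangle-\langle\Phi',\Gamma\Phi'\rangle|\\
\lesssim\||x_{13}|^{-1}(m_{12}\Phi+\Phi')\|\,\|K\langle Kx_{13}\rangle^{-1}m_{12}(1-m_{32})\Phi\|,
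\end{multline*}
which is negligible by \eqref{b} and \eqref{c}.

(Step 4) By \eqref{kin} and Steps 2 and 3, there is a negligible family $e_K$ such that
\[
\frac d{dt}\langle\Psi,A_K\Psi\rangle\ge15Q_\mu-CME_\mu-|e_K|,
\]
with $C$ independent of $K$ and $\mu$. We average this over $K=1,2,\dots,2^{n-1}$. By the Cauchy--Schwarz inequality, the average of $\int_J|e_K|\,dt$ is at most $C_\mu n^{-1/2}$. Since $|\langle\Psi,A_K\Psi\rangle|\lesssim2^nM^2$ for all $t$, taking the time average gives
\[
15\av Q_\mu\le CM\av E_\mu+C_\mu n^{-1/2}.
\]
Letting $n\to\infty$ proves Proposition \ref{mor}. \qed

\section{Scattering and wave operators}\label{s5}

We consider positive times. Negative times are treated by complex conjugation, which reverses the direction of time in \eqref{H}.

\begin{lemma}\label{decay}
We have $\av\|V(t)\|_\infty=0$.
\end{lemma}

\begin{proof}
By Propositions \ref{light} and \ref{mor}, $\av Q_\mu\to0$ as $\mu\to0$. But $Q_\mu$ increases as $\mu$ decreases. Hence $\av Q_\mu=0$ for every $\mu$.

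The integral of $\rho_h$ over any unit ball is $O(Q_\mu^{1/2})$. By (W), for every $\epsilon>0$,
\[
\|V\|_\infty\le C_\epsilon Q_\mu^{1/2}+\|w1_{|x|\le\epsilon}\|_{r/2}\|\rho\|_q+\|w\|_{r/2}\|\rho_\ell\|_q .
\]
Lemma \ref{local} now gives
\[
\av\|V\|_\infty\lesssim\|w1_{|x|\le\epsilon}\|_{r/2}+\|\gamma_\ell\|_{\Sch^\beta}.
\]
The right hand side tends to zero as $\epsilon,\mu\to0$.
\end{proof}

\begin{lemma}\label{free}
For every $\eta>0$ there is $t_0>0$ such that
\[
\|w*\rho[U_0(\cdot-t_0),\gamma(t_0)]\|_{X_s([t_0,\infty))}\le\eta .
\]
\end{lemma}

\begin{proof}
By \eqref{HLS} and \eqref{OS}, the light part contributes $O(\|\gamma_\ell\|_{\Sch^\beta})$ for every $t_0$. We fix $\mu$ so that this is at most $\eta/2$. It remains to treat the finitely many heavy orbitals $u_j=U(t)f_j$. For $1\le L<t_0\le t$ we write
\[
U_0(t-t_0)u_j(t_0)=U_0(t)f_j+F_j(t)+F_j'(t).
\]
Here $F_j$ and $F_j'$ are the integrals of $-iU_0(t-t')V(t')u_j(t')$ over $[0,t_0-L]$ and $[t_0-L,t_0]$ respectively. All norms below are taken over $[t_0,\infty)$. By \eqref{HLS} and \eqref{OS},
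\begin{equation}\label{easy}
\|w*|U_0f_j|^2\|_{X_s}\to0\quad(t_0\to\infty),\qquad\|w*|F_j'|^2\|_{X_s}\lesssim\Big(\int_{t_0-L}^{t_0}\|V\|_\infty dt'\Big)^2 .
\end{equation}

By the dispersive estimate and Lemma \ref{local},
\[
\|F_j(t)\|_\infty\lesssim\int_0^{t_0-L}(t-t')^{-d/2}\|V(t')\|_2\,dt'\lesssim L^{-1/2}.
\]
Hence $\|w*|F_j|^2\|_{L^\infty_{t,x}}\lesssim L^{-1}$. On the other hand,
\[
F_j(t)=U_0(t-t_0+L)u_j(t_0-L)-U_0(t)f_j
\]
is a free solution of $L^2$ norm at most $2$. Choose $\theta<1$ with $\theta r>d+1$ and $\theta d\ge2$. Young's inequality and \eqref{OS} give
\[
\|w*|F_j|^2\|_{L^{\theta r/d}_tL^{\theta s/2}_x}\le\|w\|_{\theta d/2}\||F_j|^2\|_{Y_{\theta r}}\lesssim1 .
\]
Since $X_s=L^{r/d}_tL^{s/2}_x$, the last two bounds imply $\|w*|F_j|^2\|_{X_s}\lesssim L^{\theta-1}$, uniformly in $t_0$.

We first choose $L$ large. By Lemma \ref{decay}, there are arbitrarily large $t_0$ for which the integral in \eqref{easy} is as small as we wish. For such a $t_0$, the heavy part contributes at most $\eta/2$.
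\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $t_0$ from Lemma \ref{free} and put $y(t_1)=\|V\|_{X_s([t_0,t_1])}$. This function is finite and continuous, and $y(t_0)=0$. With $S$ and $S_0$ as in Lemma \ref{pert}, we have the pointwise bound
\[
\rho\le2\rho[S_0,\gamma(t_0)]+2\rho[S-S_0,\gamma(t_0)].
\]
As long as $y\le\epsilon_s$, Lemma \ref{pert} (ii), \eqref{holder} and \eqref{HLS} therefore give
\[
y\le2\eta+Cy^2\|\gamma_0\|_{\Sch^\beta}.
\]
If $\eta$ is small, a continuity argument shows that $y\le4\eta$ for all $t_1$. Together with Lemma \ref{local} and time reversal, this proves $V\in X_s(\R)$.

Divide $\R$ into finitely many intervals on which $\|V\|_{X_s}\le\epsilon_s$. The constants in Lemma \ref{pert} (ii) do not depend on the interval, so
\[
\|WU\|_{\Sch^{2\kappa}}^2\lesssim\|W^2\|_{X_\kappa(\R)},\qquad d+1<\kappa<\infty .
\]
By \eqref{holder}, this proves (i) for $q>1$. The case $q=1$ follows from unitarity.

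For $t_1<t_2$, Duhamel's formula gives
\[
\|U_0(-t_2)U(t_2)-U_0(-t_1)U(t_1)\|\le\|1_{[t_1,t_2]}V^{1/2}U_0\|\,\|1_{[t_1,t_2]}V^{1/2}U\|\lesssim\|V\|_{X_s([t_1,t_2])}.
\]
Hence $U_0(-t)U(t)$ converges in norm to a unitary operator $\Omega_\pm$ as $t\to\pm\infty$. Assertion (ii) holds with $\gamma_\pm=\Omega_\pm\gamma_0\Omega_\pm^*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{complete}]
Let $0\le\gamma_+\in\Sch^\alpha$ and $I=[t_0,\infty)$. For small $\epsilon>0$, let $\mathcal B$ be the set of all $0\le\varrho\in Y_r(I)$ of norm at most $\epsilon$. If $\varrho\in\mathcal B$, then $w*\varrho\in L^1_\loc(I;L^\infty)$ and $\|w*\varrho\|_{X_s(I)}\lesssim\epsilon$. As in the preceding proof, the linear equation with potential $w*\varrho$ has a unique unitary solution $U_\varrho(t)$ such that $U_0(-t)U_\varrho(t)\to1$ in norm as $t\to\infty$. It satisfies \eqref{dual} uniformly in $\varrho$. For $\varrho,\tilde\varrho\in\mathcal B$,
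\[
U_\varrho(t)-U_{\tilde\varrho}(t)=i\int_t^\infty U_\varrho(t)U_\varrho(t')^*\big(w*(\varrho-\tilde\varrho)\big)(t')\,U_{\tilde\varrho}(t')\,dt' .
\]
The Gohberg--Krein theorem and \eqref{holder} give
\[
\|\rho[U_\varrho-U_{\tilde\varrho},\gamma_+]\|_{Y_r(I)}\lesssim\|\varrho-\tilde\varrho\|_{Y_r(I)}^2 .
\]
Define $\mathcal F\varrho=\rho[U_\varrho,\gamma_+]$. Taking $\tilde\varrho=0$, we get
\[
\|\mathcal F\varrho\|_{Y_r(I)}\le2\|\rho[U_0,\gamma_+]\|_{Y_r(I)}+C\epsilon^2,
\]
which is at most $\epsilon$ if $\epsilon$ is small and $t_0$ is large. We also have the pointwise bound
\[
|\mathcal F\varrho-\mathcal F\tilde\varrho|\le\rho[U_\varrho-U_{\tilde\varrho},\gamma_+]^{1/2}\big((\mathcal F\varrho)^{1/2}+(\mathcal F\tilde\varrho)^{1/2}\big).
\]
So $\mathcal F$ has Lipschitz constant $O(\epsilon^{1/2})$, and it is a contraction of $\mathcal B$.

Its fixed point $\varrho$ gives a solution $U_\varrho\gamma_+U_\varrho^*$ of \eqref{H} on $I$ with asymptotic state $\gamma_+$. This solution extends to $\R$ by the theorem of Frank and Sabin, and its value at $t=0$ is unitarily equivalent to $\gamma_+$. This proves surjectivity.

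Conversely, by Theorem \ref{main}, the density of any solution with asymptotic state $\gamma_+$ lies in $\mathcal B$ once $t_0$ is large. It is a fixed point of $\mathcal F$, because $U_\rho=U\Omega_+^*$. Two such solutions therefore agree on $I$, and hence on $\R$. This proves injectivity.
\end{proof}

\end{document}
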